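\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Fl}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\db}{\bar\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{problem*}{Open problem}
\numberwithin{equation}{section}

\begin{document}
\title[Stability of vortices and algebraic curves]{Quantitative stability of Yang--Mills--Higgs vortices and algebraic curves in the complex projective plane}
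\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integral two-cycle of degree $d$ in $\CP^2$ whose area exceeds the Wirtinger bound by $\delta\le1$ lies within flat distance $C_d\sqrt\delta$ of an algebraic curve. The power is optimal, and the constant is uniform over all singularities and multiplicities. We deduce stability of the Bogomolny inequality for the self-dual $U(1)$-Yang--Mills--Higgs energy $E_\epsilon$ on $\CP^2$: the Jacobian of a pair with discrepancy $\delta$ lies within $C_d(\sqrt\delta+\epsilon)$ of an algebraic curve, and both terms are necessary. The main tool is a $\db$-estimate for families of polynomials, in a norm that measures the motion of their roots.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and main results}
Let $(u,\nabla)$ be a section and a metric connection on a Hermitian line bundle, with real curvature two-form $F=iF_\nabla$. The self-dual Yang--Mills--Higgs energy and the Jacobian are
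\[
E_\epsilon(u,\nabla)=\int|\nabla u|^2+\epsilon^2|F|^2+\frac{(1-|u|^2)^2}{4\epsilon^2},\qquad J(u,\nabla)=F+d\ang{\nabla u,iu}.
\]
In two dimensions the minimizers are classified by their zeros \cite{Tau}. Halavati \cite{Hal} proved that the squared distance of a pair from the minimizers is bounded by its \emph{discrepancy}, the excess of its energy over the minimum. Zhao \cite{Zha} strengthened the norms using the gradient flow.

The motivation for \cite{Hal} is the quantitative study of minimizers in higher dimensions, where $E_\epsilon$ approximates the codimension-two area \cite{PS,PPS}. There the planar estimate is applied on transversal slices. This is an ingredient in the excess decay of De Philippis, Halavati and Pigati \cite{DHP} at multiplicity one, and in the analysis by Li and Orriols \cite{LO} near a smooth submanifold with multiplicity. Slicing shows that most slices are close to some vortex, but it does not assemble these vortices into a solution.

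Four is the first dimension with a rich family of minimizers. On a K\"ahler surface they correspond to holomorphic curves \cite{Bra}, which may branch, cross and carry multiplicity. In $\R^4$, Badran \cite{Bad} has shown that all stable solutions of quadratic energy growth are of this holomorphic type. In this article we prove stability of the whole family on $\CP^2$.

Let $X=\CP^2$ carry the Fubini--Study form $\omega$, normalized so that lines have area $\pi$, and let $L=\mathcal O(d)$ with $d\ge1$. A \emph{curve of degree $d$} is the divisor, with multiplicities, of a nonzero homogeneous polynomial of degree $d$. By Bradlow's theorem \cite{Bra}, if $8d\epsilon^2<1$ then $\min E_\epsilon=2\pi^2d-4\pi^2d^2\epsilon^2$, and every curve of degree $d$ is the zero divisor of a minimizer, unique up to gauge.

We regard closed two-forms as two-dimensional cycles. For a null-homologous cycle $S$ we use the flat norm
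\[
\Fl(S)=\sup\{S(\alpha):\alpha\in\Omega^2(X),\ |d\alpha|\le1\},
\]
which is the least mass of a real current with boundary $S$.

\begin{thm}\label{main}
For every $d\ge1$ there is a constant $C_d$ with the following property. Let $8d\epsilon^2<1$, and let $(u,\nabla)$ be a smooth pair on $L$ with $\delta=E_\epsilon(u,\nabla)-\min E_\epsilon\le1$. Then there is a curve $D$ of degree $d$, with associated minimizer $(u_0,\nabla_0)$, such that
\[
\Fl\big(J(u,\nabla)-2\pi D\big)+\Fl\big(J(u,\nabla)-J(u_0,\nabla_0)\big)\le C_d\big(\sqrt\delta+\epsilon\big).
\]
\end{thm}

\subsection{Results for the area functional}
Most of the work goes into the limiting case $\epsilon=0$. An integral two-cycle $T$ of degree $d$ satisfies Wirtinger's inequality $\M(T)\ge\pi d$. By King's theorem \cite{King} (see also \cite{HS}), equality holds exactly for algebraic curves. We prove the sharp quantitative form of this theorem.

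\begin{thm}\label{cycles}
For every $d\ge1$ there is a constant $C_d$ such that, for every integral two-cycle $T$ of degree $d$ in $\CP^2$, there is a curve $D$ of degree $d$ with
\[
\Fl(T-D)\le C_d\big(\sqrt\delta+\delta\big),\qquad \delta=\M(T)-\pi d .
\]
\end{thm}

Sharp stability inequalities for the area are known at smooth strictly stable submanifolds, by De Philippis--Maggi \cite{DM} and Inauen--Marchese \cite{IM}. They are also known at hypercones with an isolated singularity \cite{DM,Liu,Niu}. Those results concern one minimizer of multiplicity one. Here the minimizers form a degenerating family, which contains every plane curve singularity of degree $d$ as well as multiple components. To our knowledge, no sharp estimate was known in such a situation.

If the K\"ahler angle of $T$ is at most $t$, then $\M(T)\cos t\le\pi d$. This gives the following consequence.

\begin{corollary}
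An integral cycle of degree $d$ with K\"ahler angle at most $t\le1$ lies within flat distance $C_dt$ of a curve of degree $d$. In particular, if an almost complex structure is at small $C^0$ distance $t$ from the standard one, then each of its pseudoholomorphic curves of degree $d$ lies within $C_dt$ of an algebraic curve.
\end{corollary}

In Section \ref{optimal} we show that the power of $\delta$ is optimal in both theorems, and that $\epsilon$ cannot be omitted from the bound on $J-2\pi D$. We do not know whether it is needed in the bound on $J-J(u_0,\nabla_0)$. Thus our estimate for the distance to the minimizers is sharp for $\delta\ge\epsilon^2$, and the following question remains.

\begin{problem*}
For $\delta\ll\epsilon^2$, is there a minimizer with $\Fl(J(u,\nabla)-J(u_0,\nabla_0))\le C_d\sqrt\delta$?
\end{problem*}

\subsection{Outline of the proof}
As in \cite{HS}, we project from a point and encode the slices of a cycle by monic polynomials, whose coefficients are almost holomorphic. Correcting the coefficients separately changes them by $\sqrt\delta$, and this can move the roots by $\delta^{1/2d}$. The problem is to avoid this loss.

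\fbox{\textbf{Step 1.}} In Section \ref{vortex} we regularize a pair by the gradient flow.

\fbox{\textbf{Step 2.}} In Section \ref{families} we solve the $\db$-equation in a norm which measures the displacement of roots at resolution $r=\sqrt\delta$. This norm is built from the non-holomorphic family itself, so the estimates for subharmonic weights of \cite{FS,Ber} do not apply. We use instead that the dual equation is triangular with respect to the number of roots involved.

\fbox{\textbf{Step 3.}} In Section \ref{selection} we pass from a cycle to a family of polynomials. Some slices contain negatively oriented points. A selection principle and a generic projection make their contribution small enough. This proves Theorem \ref{cycles}.

\fbox{\textbf{Step 4.}} In Section \ref{pairs} we add to $u$ a random combination of its rotations at scale $\epsilon$. The zero set of the sum is close to the Jacobian and has area at most $\pi d+C\delta$. Theorem \ref{main} follows.

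Throughout, $C$, $c$ and the constants in $\lesssim$ depend only on $d$. We will use that $\Fl(d\beta)\le\|\beta\|_{L^1}$ for one-forms $\beta$, and that $\Fl(S)\lesssim\M(S)$ for null-homologous $S$.

\section{The vortex equations}\label{vortex}
\subsection{The discrepancy}
Write $\nabla=\nabla^0-ia$, where $\nabla^0$ is the standard $SU(3)$-invariant connection on $L$, with curvature $F_0$. Set $h=\frac12(1-|u|^2)$ and $j=\ang{\nabla u,iu}$, and let $e_\epsilon$ be the energy density. Then $J=F+dj$ and $|J|\le e_\epsilon$.

With $\Lambda F=\ang{F,\omega}$ we have
\[
\int|\nabla u|^2=\int2|\db_\nabla u|^2+|u|^2\Lambda F,\qquad |F|^2=(\Lambda F)^2+4|F^{0,2}|^2-\star(F\wedge F).
\]
Since $\int\Lambda F=2\pi^2d$ and $\int F\wedge F=4\pi^2d^2$, the discrepancy equals
\begin{equation}\label{bog}
\delta=\int_X2|\db_\nabla u|^2+4\epsilon^2|F^{0,2}|^2+\big(\epsilon\Lambda F-h/\epsilon\big)^2 .
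\end{equation}

\subsection{Estimates on regular pairs}
We call a smooth pair \emph{regular} if
\begin{equation}\label{regular}
|u|\le1,\qquad |F|\le C\epsilon^{-2},\qquad \int_{B_\rho(x)}e_\epsilon\le C\rho^2\quad\text{for all }x\in X,\ \rho>0 .
\end{equation}
The next lemma uses the regularization of Parise, Pigati and Stern \cite[Section 6]{PPS}. We repeat their estimates, which are short on $\CP^2$.

\begin{lemma}\label{flow}
For every smooth pair with discrepancy $\delta\le1$ and Jacobian $J$, there is a regular pair with discrepancy at most $\delta+\epsilon^2$ whose Jacobian $J'$ satisfies $\Fl(J-J')\lesssim\sqrt\delta+\epsilon$. Minimizers are regular.
\end{lemma}
\begin{proof}
Replacing $u$ by $u/\max(1,|u|)$ does not increase the energy. It changes $j$ by at most $2\int|h||\nabla u|\lesssim\epsilon$ in $L^1$. After smoothing, we may therefore assume that $|u|\le1$ and that the discrepancy is at most $\delta+\epsilon^2$.

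Consider the gradient flow
\[
\dot u=-\nabla^*\nabla u+\epsilon^{-2}hu,\qquad \dot a=-d^*F+\epsilon^{-2}j .
\]
It has a smooth solution for all times, with $|u|\le1$ and $\frac d{dt}E_\epsilon=-2\int|\dot u|^2+\epsilon^2|\dot a|^2$ \cite[Section 6]{PPS}. (The bundle there is trivial; the background connection only adds smooth lower order terms.) Since $\dot J=d(2\ang{\nabla u,i\dot u}+2h\dot a)$, the Jacobian moves by at most $C(\delta+\epsilon^2)^{1/2}$ in flat norm up to time $2$. We show that the pair at time $2$ is regular.

The curvature operator of $X$ is nonnegative, so
\[
(\partial_t-\Delta)|F|\le\epsilon^{-2}\big(|\nabla u|^2-|u|^2|F|\big),\qquad(\partial_t-\Delta)h=|\nabla u|^2-\epsilon^{-2}|u|^2h .
\]
Hence $(\epsilon|F|-h/\epsilon)_+$ is a subsolution of the heat equation. It is bounded in $L^2$, so $\epsilon|F|\le h/\epsilon+C$ for $t\ge1$. This gives the bound on $F$.

Let $k$ be the heat kernel with pole $x$ at time $\tau=2+\rho^2-t$, where $\rho\le1$. Put $\Phi(t)=\int ke_\epsilon$ and $S(Y,Y)=|\nabla_Yu|^2+\epsilon^2|\iota_YF|^2$. We integrate by parts using
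\[
\operatorname{div}(e_\epsilon\,\mathrm{Id}-2S)(Y)=-2\ang{\dot u,\nabla_Yu}-2\epsilon^2\ang{\dot a,\iota_YF}
\]
and complete the square. This gives $\Phi'\le-2\int\ang{S,\nabla^2k-dk\otimes dk/k}$.

As $X$ has nonnegative sectional curvature and parallel Ricci tensor, Hamilton's inequality \cite{Ham} gives $\nabla^2k-dk\otimes dk/k\ge-\frac k{2\tau}\mathrm{Id}$. Also, for $t\ge1$,
\[
\operatorname{tr}S=e_\epsilon+\epsilon^2|F|^2-h^2/\epsilon^2\le e_\epsilon+C\sqrt{e_\epsilon}.
\]
Thus $(\tau\Phi)'\le C\tau^{-1/2}(\tau\Phi)^{1/2}$ on $[1,2]$, and $\rho^2\Phi(2)\lesssim1$. Since $k\gtrsim\rho^{-4}$ on $B_\rho(x)$ at $t=2$, the density bound follows.

Finally, minimizers satisfy $|u|\le1$ and are stationary for the flow, so they are regular.
\end{proof}

\begin{lemma}\label{coulomb}
Let $(u,\nabla)$ be regular with discrepancy $\delta$, in the gauge $d^*a=0$. Then $a^{0,1}=i\db\varphi+b$ with $\varphi$ real, and, with $m=1+|a|+|d\varphi|$,
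\[
\|b\|_{W^{1,2}}\lesssim\frac{\sqrt\delta}\epsilon,\qquad\|a\|_{W^{1,2}}+\|d\varphi\|_{W^{1,2}}+\|m\|_{L^\infty}\lesssim\frac1\epsilon,\qquad\int_Xm^4\lesssim\frac1{\epsilon^2}.
\]
\end{lemma}
\begin{proof}
Since $H^{0,1}(X)=0$, the Hodge decomposition gives $a^{0,1}=i\db\varphi+b$ with $\db^*b=0$ and $\db b=F^{0,2}$. The condition $d^*a=0$ lets us take $\varphi$ real, and then $\Delta\varphi=\Lambda(F-F_0)$. The $W^{1,2}$ bounds follow from \eqref{bog} and elliptic estimates.

For the remaining bounds we use Hedberg's argument \cite{Hed}. Both $a$ and $d\varphi$ are obtained from $F-F_0$ by kernels of size $\dist^{-3}$, with gradients of size $\dist^{-4}$. Split the kernels smoothly at distance $\rho\le1$. The inner part contributes at most $C\rho(1+\mathcal M|F|)$, where $\mathcal M$ is the maximal operator. In the outer part write $F=J-dj$ and integrate by parts. By \eqref{regular} we have $\int_{B_t}|J|\lesssim t^2$ and $\int_{B_t}|j|\lesssim t^3$, so this part contributes at most $C/\rho$.

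Optimizing in $\rho$ gives $m^2\lesssim1+\mathcal M|F|$. We conclude from $|F|\lesssim\epsilon^{-2}$ and $\int|F|^2\lesssim\epsilon^{-2}$.
\end{proof}

\section{Stability of polynomial families}\label{families}
\subsection{A norm adapted to the roots}
Fix $r\in(0,1]$. Let $\A_d(\C)$ be the space of unordered $d$-tuples $f=(f_i)$. Its metric is $\G(f,f')=\min\max_i|f_i-f_i'|$, the minimum being over orderings. We identify $f$ with the polynomial $P_f(W)=\prod_i(W-f_i)$.

Let $V$ be the space of polynomials of degree less than $d$, with a fixed norm $|\cdot|$. For nonempty $S\subset\{1,\dots,d\}$ and $v\in V$ set
\[
v_S(f)=r^{|S|-1}\prod_{i\notin S}(W-f_i),\qquad |v|_f=\min\Big\{\sum_S|c_S|:\ v=\sum_Sc_Sv_S(f)\Big\}.
\]
We also write $|v|_P$ when $P=P_f$. For $\eta\in V^*$, $1\le j\le d$ and $1\le k\le2^d$ define
\[
H_j(\eta,P)=\max_{|S|\ge j}|\eta(v_S)|,\qquad \Pi_{j,k}(\eta,P)=\sum_{|S|=j}\eta(v_S)^k ,
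\]
and put $H_{d+1}=0$. Then $H_1(\cdot,P)$ is the norm dual to $|\cdot|_P$. Being symmetric in the roots, $\Pi_{j,k}$ is a holomorphic polynomial in $\eta$ and the coefficients of $P$.

The following facts are proved in Appendix \ref{appendix}.

\begin{lemma}\label{poly}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\G(f,f')\lesssim r$, then $|P_{f'}-P_f|_f\lesssim\G(f,f')$, and the norms $|\cdot|_f$ and $|\cdot|_{f'}$ are comparable.
\item For all $f,f'$ we have $\G(f,f')\lesssim r+|P_{f'}-P_f|_f$.
\item If $\max_i|f_i|\lesssim1$, then $|v|\lesssim|v|_f\lesssim r^{1-d}|v|$.
\item The derivative of $\Pi_{j,k}$ at $(\eta,P)$ in the direction $(\xi,v)$ is at most
\[
CH_j(\eta,P)^{k-1}\big(H_1(\xi,P)+r^{-1}H_{j+1}(\eta,P)\,|v|_P\big).
\]
\end{enumerate}
\end{lemma}

The important feature of (iv) is that $|v|_P$ is multiplied by $H_{j+1}$ rather than $H_j$.

\subsection{The weighted $\db$-estimate}
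We identify sections of $\mathcal O(k)\to\CP^1$ with functions of \emph{weight} $k$ on $S^3\subset\C^2$, meaning that $\phi(e^{it}Z)=e^{ikt}\phi(Z)$. The Cauchy--Riemann operator becomes the vector field $\db=Z_1\partial_{\bar Z_2}-Z_2\partial_{\bar Z_1}$. It is divergence free, commutes with $SU(2)$ and raises the weight by $2$. Negative bundles have no holomorphic sections. So for $\phi$ of a fixed negative weight, the elliptic estimate and the Sobolev inequality on $\CP^1$ give
\begin{equation}\label{sobolev}
\|\phi\|_{L^s}\le C\|\db\phi\|_{L^t},\qquad \tfrac1t=\tfrac1s+\tfrac12,\quad2<s<\infty .
\end{equation}

A \emph{monic family} is $P(Z)=W^d+\sum_{k=1}^dc_k(Z)W^{d-k}$ with $c_k$ of weight $k$. If $\db P=0$, then $P$ is a homogeneous polynomial in $(Z,W)$. From now on we fix
\[
\kappa=\frac1{2^{d+2}d},\qquad\frac1q=\frac12+\kappa,\qquad\frac1{q'}=\frac12-\kappa .
\]

\begin{proposition}\label{dbar}
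Let $P$ be a smooth monic family and let $\theta=|\db P|_P$. If $\|\theta\|_{L^q}\lesssim r$, then there is a holomorphic monic family $Q$ with
\[
\big\||Q-P|_P\big\|_{L^{q'}}\lesssim\|\theta\|_{L^q}.
\]
\end{proposition}
\begin{proof}
\fbox{\textit{Step 1.}} We pass to the dual problem. Consider maps $\xi:S^3\to V^*$ whose component dual to $W^{d-k}$ has weight $-k$. By the Hahn--Banach theorem, the least value of the left hand side is the supremum of $|\int\xi(P-W^d)|$ over those $\xi$ for which
\[
\|H_1(\xi,P)\|_{L^q}\le1,\qquad\int\xi(Q-W^d)=0\quad\text{for all holomorphic monic }Q .
\]
These are finitely many linear conditions, so smooth $\xi$ suffice. By Serre duality $\xi=\db\eta$, where $\eta$ is smooth and its components have weights $-k-2$. Writing $H_j=H_j(\eta,P)$, we have
\[
\Big|\int\xi(P-W^d)\Big|=\Big|\int\eta(\db P)\Big|\le\|H_1\|_{L^{q'}}\|\theta\|_{L^q}.
\]

\fbox{\textit{Step 2.}} Let $1/s_j=(d+1-j)\kappa$. We show by downward induction on $j$ that $\|H_j\|_{L^{s_j}}\lesssim1$. As $s_1\ge q'$, this will finish the proof.

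The case $j=d+1$ is trivial. Assume the bound for $j+1$, and set
\[
R=H_1(\xi,P)+H_{j+1}\frac\theta r,\qquad \frac1t=\frac1{s_{j+1}}+\frac1q=\frac1{s_j}+\frac12 .
\]
H\"older's inequality gives $\|R\|_{L^t}\lesssim1$.

The smooth function $\Pi_{j,k}=\Pi_{j,k}(\eta,P)$ has weight $-k(j+2)$. By Lemma \ref{poly}(iv) it satisfies $|\db\Pi_{j,k}|\lesssim H_j^{k-1}R$. Since $k/s_j\le1/4$, we may apply \eqref{sobolev} with $s=s_j/k$:
\[
\|\Pi_{j,k}\|_{L^{s_j/k}}\lesssim\|H_j\|_{L^{s_j}}^{k-1}\|R\|_{L^t}\lesssim\|H_j\|_{L^{s_j}}^{k-1}.
\]
There are at most $2^d$ sets $S$ with $|S|=j$. Newton's identities bound the corresponding numbers $\eta(v_S)$ by their power sums, so
\[
H_j\lesssim H_{j+1}+\sum_{k=1}^{2^d}|\Pi_{j,k}|^{1/k}.
\]
Therefore $\|H_j\|_{L^{s_j}}\lesssim1+\sum_k\|H_j\|_{L^{s_j}}^{1-1/k}$. The left hand side is finite, hence it is bounded by a constant.
\end{proof}

\section{A selection principle and the stability of algebraic curves}\label{selection}
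Let $T$ be an integral cycle of degree $d$ with $\M(T)\le\pi d+\delta$, where $0<\delta\le1/4$. We fix two scales,
\begin{equation}\label{scales}
r=\sqrt\delta,\qquad\sigma=r^{2d/\kappa}.
\end{equation}
Thus $\sigma^{2\kappa}=r^{4d}$ and $\log(1/\sigma)\lesssim\log(1/\delta)$.

\subsection{The selection principle}
Penalization by the flat norm goes back to White \cite{Whi}. For selection principles in stability problems see \cite{CL,DM,IM,Hal}.

\begin{lemma}\label{select}
There are a semialgebraic integral cycle $T'$ of degree $d$ and a ball $\Omega\subset X$ of radius $c$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\M(T')\le\pi d+2\delta$ and $\Fl(T'-T)\le2\delta$;
\item $\dist(\Omega,\spt T')\ge c$;
\item $\|T'\|(B_\rho(x))\le C\rho^2$ for all $x\in X$ and $\rho\ge\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_1$ minimize $\M(\cdot)+\Fl(\cdot-T)$ among integral cycles of degree $d$. Comparison with $T$ and Wirtinger's inequality give $\M(T_1)\le\pi d+\delta$ and $\Fl(T_1-T)\le\delta$.

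Flowing $T_1$ for time $t$ along a vector field $Y$ moves it by at most $|t|\int|Y|\,d\|T_1\|+o(t)$ in flat norm. Hence its generalized mean curvature is bounded by $1$. The monotonicity formula gives
\[
c\rho^2\le\|T_1\|(B_\rho(x))\le C\rho^2\qquad\text{for }x\in\spt T_1,\ \rho\le1 .
\]
So the $\rho$-neighborhood of $\spt T_1$ has volume at most $C\rho^2$, and some point of $X$ is at a definite distance from $\spt T_1$.

Embed $X$ isometrically as an algebraic submanifold of Euclidean space. By polyhedral approximation \cite[4.2.20--21]{Fed}, $T_1$ is a flat limit of polyhedral cycles supported in shrinking neighborhoods of $\spt T_1$, with converging masses. Their nearest point projections to $X$ are semialgebraic, and the mass measures of these converge weakly to $\|T_1\|$. Take $T'$ far enough along this sequence.
\end{proof}

We replace $T$ by $T'$ until the proof of Theorem \ref{cycles}.

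\subsection{A generic projection}
For $p\in\Omega$ let $\pi_p:X\setminus\{p\}\to\CP^1$ be the projection from $p$. Let $x$ be a smooth point of $T$, with oriented unit tangent plane $\vec T$. Put $\gamma(x)=1-\omega(\vec T)$, so that $\int\gamma\,d\|T\|\le2\delta$.

Choose unitary coordinates $(z,w)$ on $T_xX$ in which the fiber of $\pi_p$ is $\{z=0\}$, and put $\lambda(x)=\frac i2dz\wedge d\bar z(\vec T)$. Up to a positive factor comparable to $1$, this is the Jacobian of $\pi_p$ on $T$. Splitting $\vec T$ into its self-dual and anti-self-dual parts, we find
\begin{equation}\label{linalg}
|dz\wedge dw(\vec T)|^2=1-(1-\gamma)^2\le2\gamma,\qquad\lambda=\tfrac12(1-\gamma+\nu_T\cdot\nu_p)\ge-\tfrac12\gamma .
\end{equation}
Here $\nu_T\in S^2$ depends only on $\vec T$, and $\nu_p\in S^2\cong\mathbb P(T_xX)$ is the direction of the fiber.

\begin{lemma}\label{generic}
There is $p\in\Omega$ such that
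\begin{gather*}
\int|\lambda|^{-1/2}\,d\|T\|\lesssim1,\qquad\int\gamma^{q/2}|\lambda|^{1-q}\,d\|T\|\lesssim\delta^{q/2},\\
\iint_{\dist(\pi_px,\pi_py)\le2\sigma}\gamma(x)\,d\|T\|(x)\,d\|T\|(y)\lesssim\sigma^2\delta\log(1/\delta).
\end{gather*}
\end{lemma}
\begin{proof}
It suffices to bound the averages over $p\in\Omega$. If $p$ is uniformly distributed in $X$, then $\nu_p$ is uniform on $S^2$, so $\lambda(x)$ is uniform on an interval of length one. Hence $|\lambda(x)|^{-s}$ has bounded average for each $s<1$. Since $q<2$ and $\int\gamma^{q/2}\,d\|T\|\lesssim\delta^{q/2}$, the first two bounds follow.

For unit representatives in $\C^3$ we have $\dist(\pi_px,\pi_py)\gtrsim|\det(p,x,y)|=|x\wedge y|\,|\ang{p,\nu}|$, where $\nu$ is a unit vector depending on $x$ and $y$. So the pair $(x,y)$ lies in the last domain of integration with probability at most $C\sigma^2/(\sigma^2+\dist(x,y)^2)$. Integrate in $y$ using Lemma \ref{select}(iii), and then in $x$.
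\end{proof}

Choose coordinates $[Z:W]$, $Z\in\C^2$, with $p=[0:1]$. Then $\spt T\subset\{|W|\le R|Z|\}$ with $R\lesssim1$.

The cycle $T$ is semialgebraic and $\lambda\ne0$ almost everywhere. So, off a closed semialgebraic subset of $\CP^1$ of dimension at most one, $T$ is locally a sum of smooth sheets $x_i=[Z:f_i(Z)]$, $Z\in S^3$. We repeat the sheets according to multiplicity and write $\lambda_i=\lambda(x_i)$, $\gamma_i=\gamma(x_i)$. The slice
\[
T_Z=\sum_i\operatorname{sign}(\lambda_i)\,\delta_{f_i(Z)}
\]
has total mass $d$. We measure differences of slices in the norm $\|\cdot\|$ dual to $1$-Lipschitz functions.

All but finitely many fibers meet $\spt T$ in a finite set. Near such a fiber the local intersection numbers are constant, because $\partial T=0$, and the number of sheets is bounded. Thus $Z\mapsto T_Z$ extends continuously to the complement of finitely many circles in $S^3$.

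Let $n(Z)$ be the number of sheets, and let $B\subset S^3$ be the set where some $\lambda_i$ is negative. Define
\[
A=\sum_i\frac1{|\lambda_i|},\qquad\beta=\sum_i\frac{\gamma_i}{|\lambda_i|},\qquad g_0=\sum_i|\db f_i|,\qquad g=\sum_i\big(1+|\nabla f_i|\big).
\]
By the area formula, $\int_{S^3}\sum_i\psi(x_i)$ is comparable to $\int\psi|\lambda|\,d\|T\|$ for $\psi\ge0$. In particular $\int A\lesssim1$ and $\int\beta\lesssim\delta$. We write $\ang\phi(Z)$ for the average of $\phi$ over the ball $B_\sigma(Z)\subset S^3$.

\begin{lemma}\label{slices}
We have $g\lesssim g_0+A^{1/2}$ off $B$, and
\[
|B|\lesssim\delta,\qquad\int_Bg\lesssim\delta^{2/3},\qquad\|\ang g\|_{L^2}\lesssim1,\qquad\|g_0\one_{B^c}\|_{L^q}+\|\ang{g\one_B}\|_{L^q}\lesssim r .
\]
\end{lemma}
\begin{proof}
In the coordinates of \eqref{linalg}, a tangent plane is a graph $w=\mu_1z+\mu_2\bar z$. We have $2|\mu_2||\lambda|=|dz\wedge dw(\vec T)|$ and $\big||\mu_1|^2-|\mu_2|^2\big|\,|\lambda|\le1$. Hence
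\[
|\db f_i|\lesssim\gamma_i^{1/2}|\lambda_i|^{-1},\qquad1+|\nabla f_i|\lesssim|\db f_i|+|\lambda_i|^{-1/2}.
\]
Off $B$ there are exactly $d$ sheets. This proves the pointwise bound and, by Lemma \ref{generic}, the bound on $g_0\one_{B^c}$.

By \eqref{linalg}, each negative sheet contributes at least $2$ to $\beta$. So $n\le d+\beta$ everywhere, and $1\le n\lesssim\beta$ on $B$. In particular $|B|\lesssim\delta$. The Cauchy--Schwarz inequality gives $g^2\lesssim(n+\beta)A$, and therefore
\begin{equation}\label{gbound}
g^2\lesssim(1+\beta)A,\qquad g^2\one_B\lesssim\beta A .
\end{equation}
By H\"older's inequality and Lemma \ref{generic},
\[
\int_BA\le\Big(\int_Bn\Big)^{1/3}\Big(\int\sum_i|\lambda_i|^{-3/2}\Big)^{2/3}\lesssim\delta^{1/3}.
\]
With \eqref{gbound} this gives $\int_Bg\lesssim\delta^{1/2}\delta^{1/6}=\delta^{2/3}$.

The last estimate of Lemma \ref{generic} implies $\int\ang\beta\ang A\lesssim\delta\log(1/\delta)$. By \eqref{gbound} we get $\int\ang g^2\lesssim1$ and $\int\ang{g\one_B}^2\lesssim\delta\log(1/\delta)$. Interpolation between $L^1$ and $L^2$ removes the logarithm:
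\[
\|\ang{g\one_B}\|_{L^q}\lesssim\delta^{4\kappa/3}\big(\delta\log(1/\delta)\big)^{1/2-\kappa}\lesssim\delta^{1/2}.\qedhere
\]
\end{proof}

\subsection{From slices to polynomials}
\begin{proposition}\label{curve}
There is a curve $D$ of degree $d$, contained in $\{|W|\le C|Z|\}$, such that $\|\G(T_Z,D_Z)\|_{L^{q'}(B^c)}\lesssim r$.
\end{proposition}
\begin{proof}
\fbox{\textit{Step 1.}} We remove the negative points. By Almgren's theorem \cite[Theorem 2.1]{DS}, $\A_d(\R^m)$ is bi-Lipschitz to a Lipschitz retract of a Euclidean space. Apply McShane's extension theorem to the coordinates of this embedding. We obtain a Lipschitz retraction onto $\A_d(\C^2)$ from the finitely supported signed measures of total mass $d$ on $\C^2$, with the metric $\|\cdot\|$.

Push $T_Z$ into $\C^2$ by $W\mapsto W\bar Z$ and retract. Then return to $\C$ by $y\mapsto y_1Z_1+y_2Z_2$, and project each point onto the disc $\{|W|\le R\}$. This defines $f:S^3\to\A_d(\C)$ such that $P_f$ is a bounded monic family and $f=T_Z$ off $B$.

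The map $f$ is continuous off finitely many circles. Off a semialgebraic surface it is locally Lipschitz, with metric derivative at most $Cg\in L^1$. Thus Lipschitz functions of $f$ belong to $W^{1,1}(S^3)$. By Lemma \ref{poly}(i), and since $\db P_f=-\sum_i(\db f_i)v_{\{i\}}$ off $B$,
\begin{equation}\label{rough}
|\db P_f|_f\lesssim g_0\one_{B^c}+g\one_B .
\end{equation}

Let $\chi$ be a standard mollifier at scale $\sigma$ on $SU(2)\cong S^3$, and define the smooth monic family
\[
P(Z)=(\chi*P_f)(Z)=\int\chi(k)P_{f(kZ)}\,dk .
\]
For any $\phi\in W^{1,1}$ we have both $|\db(\chi*\phi)|\lesssim\ang{|\db\phi|}$ and $|\db(\chi*\phi)|\lesssim\sigma^{-1}\ang{|\phi|}$.

\fbox{\textit{Step 2.}} Let $\theta=|\db P|_P$ and $\tau=\min(1,\sigma\ang g)$. We claim that
\begin{equation}\label{theta}
\theta\lesssim\ang{g_0\one_{B^c}}+\ang{g\one_B}+r^{-3d}\big(\ang A^{1/2}\tau^{3/4}+\sigma^{-1}\tau^{3/2}\big).
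\end{equation}
Fix $Z$; all averages below are taken at $Z$. Apply the Sobolev--Poincar\'e inequality on $B_\sigma(Z)$ to the Almgren embedding of $f$. It gives a bounded $f_*\in\A_d(\C)$ with $\ang{\G(f,f_*)^{3/2}}\lesssim\tau^{3/2}$. Put $P_*=P_{f_*}$ and $O=\{\G(f,f_*)>r\}$. Then
\[
|P(Z)-P_*|\lesssim\tau,\qquad\ang{\one_O}\lesssim(\tau/r)^{3/2}.
\]

If $\tau\ge r^d$, then \eqref{theta} follows from the crude bound $\theta\lesssim r^{1-d}\sigma^{-1}$ of Lemma \ref{poly}(iii).

Suppose $\tau<r^d$. Then $|P(Z)-P_*|_{f_*}\lesssim r$, so $|\cdot|_{P(Z)}$ is comparable to $|\cdot|_{f_*}$ by Lemma \ref{poly}(ii) and (i). Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
\tilde P=P_*+\zeta\big(\G(f,f_*)/r\big)(P_f-P_*).
\]
The difference $P_f-\tilde P$ is bounded and vanishes off $O$. Hence
\[
\big|\db\big(\chi*(P_f-\tilde P)\big)(Z)\big|_{f_*}\lesssim r^{1-d}\sigma^{-1}(\tau/r)^{3/2}.
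\]
Where $\G(f,f_*)\le2r$, the norms at $f$ and $f_*$ are comparable and $|P_f-P_*|_{f_*}\lesssim r$. So \eqref{rough} and Lemma \ref{slices} give
\[
|\db\tilde P|_{f_*}\lesssim g_0\one_{B^c}+g\one_B+g\one_O\lesssim g_0\one_{B^c}+g\one_B+A^{1/2}\one_O .
\]
Averaging, and using $\ang{A^{1/2}\one_O}\le\ang A^{1/2}\ang{\one_O}^{1/2}$, we obtain \eqref{theta}.

\fbox{\textit{Step 3.}} We have $\tau\le1$ and $\int\tau^2\lesssim\sigma^2$. Since $3q/2\ge2$ and $3/(4\kappa)\ge2$,
\[
\|\sigma^{-1}\tau^{3/2}\|_{L^q}\lesssim\sigma^{2/q-1}=\sigma^{2\kappa},\qquad\|\ang A^{1/2}\tau^{3/4}\|_{L^q}\lesssim\|\tau^{3/4}\|_{L^{1/\kappa}}\lesssim\sigma^{2\kappa}.
\]
By \eqref{scales}, \eqref{theta} and Lemma \ref{slices} we get $\|\theta\|_{L^q}\lesssim r$. Proposition \ref{dbar} provides a holomorphic monic family $Q$ with $\||Q-P|_P\|_{L^{q'}}\lesssim r$. Its coefficients are bounded in $L^1$, hence uniformly. Let $D$ be its divisor.

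The difference $P-P_f$ is bounded and has $L^1$ norm at most $C\sigma$. Therefore $\||P-P_f|_f\|_{L^{q'}}\lesssim r^{1-d}\sigma^{1/q'}\le r$. Two applications of Lemma \ref{poly}(ii) now give $\|\G(f,D_Z)\|_{L^{q'}}\lesssim r$.
\end{proof}

\subsection{Proof of stability for cycles}
Let $g_D$ be defined as $g$, using the sheets of $D$. Since $\gamma=0$ on $D$, the pointwise bound of Lemma \ref{slices} gives $\int g_D^2\lesssim\M(D)\lesssim1$. We fill $T-D$ by writing it as the Jacobian of a circle-valued map, in the spirit of \cite{ABO}.

\begin{lemma}\label{fill}
We have $\displaystyle\Fl(T-D)\lesssim\int_{S^3}\min\big(1,\|T_Z-D_Z\|\big)(g+g_D)$.
\end{lemma}
\begin{proof}
Let $S=T-D$, and write $S_Z=\sum_in_i\delta_{f_i}$ with $n_i=\pm1$, summing over the sheets of both cycles. Since $\sum_i n_i=0$, the formula
\[
\Theta=\prod_i\Big(\frac{W-f_i}{|W-f_i|}\Big)^{n_i}
\]
defines a map $X\to S^1$, which tends to $1$ at $p$. It is continuous off $\spt S$ and finitely many lines through $p$, and smooth off a semialgebraic set of dimension three.

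Cover $X\setminus\{p\}$ by two affine charts $\{(z,w):|z|\le1\}$ in which $\pi_p=z$. There the volume density is comparable to $(1+|w|)^{-6}$, and $|dz|+|dw|\lesssim(1+|w|)^2$. Recall that $\int_{E'}|w-\zeta|^{-1}\,dw\lesssim|E'|^{1/2}$ for any $E'\subset\C$. So for a set $E$ in such a chart, with slices $E_z$,
\begin{equation}\label{dtheta}
\int_E|d\Theta|\lesssim\int\sum_i(1+|\nabla f_i|)\int_{E_z}\frac{(1+|w|)^{-4}}{|w-f_i|}\,dw\,dz\lesssim\int\min\big(1,|E_z|^{1/2}\big)(g+g_D)\,dz .
\end{equation}
In particular $\Theta\in W^{1,1}(X;S^1)$.

Let $\vartheta$ be a smooth one-form on $S^1$ of integral one, supported in $\{|\cdot-1|>1/2\}$. The flat cycle $d(\Theta^*\vartheta)$ vanishes where $\Theta$ is continuous, and also near $p$. At a generic point of $S$ its multiplicity is the winding number of $\Theta$, which is the multiplicity of $S$. By the constancy theorem \cite[4.1.20, 4.1.31]{Fed}, $d(\Theta^*\vartheta)-S$ is a combination of the exceptional lines. It vanishes near $p$, so it is zero. Thus
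\[
\Fl(S)\lesssim\int_E|d\Theta|,\qquad E=\{|\Theta-1|>1/2\}.
\]

Write $S_z=\partial\Gamma$, where $\Gamma$ is a sum of segments of total length $\|S_z\|$. Then $|\Theta(z,w)-1|\le\int|w-\zeta|^{-1}\,d\|\Gamma\|(\zeta)$. Integrating over the bounded set $E_z$ gives $|E_z|\lesssim\|S_z\|\,|E_z|^{1/2}$. The lemma now follows from \eqref{dtheta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
Let $0<\delta\le1/4$. The replacement in Lemma \ref{select} costs $2\delta$ in flat norm. For the new cycle, Lemma \ref{fill}, Proposition \ref{curve} and Lemma \ref{slices} give
\begin{align*}
\Fl(T-D)&\lesssim\|\G(T_Z,D_Z)\|_{L^{q'}(B^c)}\|g+g_D\|_{L^q(B^c)}+\int_Bg+|B|^{1/2}\|g_D\|_{L^2}\\
&\lesssim r+\delta^{2/3}+\delta^{1/2}\lesssim\sqrt\delta .
\end{align*}
If $\M(T)=\pi d$, we let $\delta\to0$ and use the compactness of the space of curves. If $\delta>1/4$, any curve will do, since $\Fl(T-D)\lesssim\M(T)+\M(D)\lesssim\delta$.
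\end{proof}

\section{Stability of vortices}\label{pairs}
\subsection{From pairs to cycles}
Near a multiple component the section $u$ vanishes to high order, and \eqref{bog} gives no direct control on the tangent planes of its zero set. We therefore perturb $u$ by other almost holomorphic sections to gain transversality, an idea familiar from \cite{Don}. Here the perturbations are built from $u$ itself, so their error is again of size $\sqrt\delta$.

\begin{proposition}\label{random}
There is $\epsilon_0=\epsilon_0(d)>0$ with the following property. If $\epsilon\le\epsilon_0$ and $(u,\nabla)$ is a regular pair with discrepancy $\delta$, then there is a smooth closed oriented surface $T$ of degree $d$ with
\[
\M(T)-\pi d\lesssim\delta,\qquad\Fl\big(J(u,\nabla)-2\pi T\big)\lesssim\epsilon .
\]
\end{proposition}
\begin{proof}
\fbox{\textit{Step 1.}} We construct the perturbations. Let $k$ be uniformly distributed in the ball of radius $K\epsilon\le1$ about the identity of $SU(3)$. The law of $kx$ is supported in $B_{CK\epsilon}(x)$ and has density at most $C(K\epsilon)^{-4}$. By \eqref{regular}, the mean of $h(kx)^2$ is at most $CK^{-2}$.

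Fix $K=K(d)$ large and set $\epsilon_0=1/K$. Passing to Riemann sums, we find $k_1,\dots,k_N$ in this ball with
\begin{equation}\label{lower}
\frac1N\sum_{l=1}^N|u(k_lx)|^2\ge\frac12\qquad\text{for all }x\in X .
\end{equation}
No constant below depends on $N$.

In the gauge of Lemma \ref{coulomb}, set $w_k=e^{k^*\varphi-\varphi}k^*u$. Then
\begin{align*}
\nabla w_k&=e^{k^*\varphi-\varphi}\big[k^*(\nabla u)+\big(i(k^*a-a)+d(k^*\varphi-\varphi)\big)k^*u\big],\\
\db_\nabla w_k&=e^{k^*\varphi-\varphi}\big[k^*(\db_\nabla u)+i(k^*b-b)k^*u\big].
\end{align*}
We have $|k^*\varphi-\varphi|\lesssim1$, and $\|k^*\alpha-\alpha\|_{L^2}\lesssim\epsilon\|\alpha\|_{W^{1,2}}$ for any form $\alpha$. By Lemma \ref{coulomb} and \eqref{bog}, it follows that $\|\nabla w_k\|_{L^2}\lesssim1$ and $\|\db_\nabla w_k\|_{L^2}\lesssim\sqrt\delta$.

Differentiating along a geodesic $k(t)$ from the identity to $k$ gives
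\[
|w_k-u|(x)\lesssim\min\Big(1,\ \epsilon\int_0^1(|\nabla u|+m)(k(t)x)\,dt\Big).
\]
Therefore $\int|w_k-u|^4\lesssim\epsilon^2\int|\nabla u|^2+\epsilon^4\int m^4\lesssim\epsilon^2$.

Let $U=(U_0,\dots,U_N)$, where $U_0=u$ and $U_l=N^{-1/2}(w_{k_l}-u)$. Let $\mu=\sum_{l\ge1}|U_l|^2$. The estimates above and \eqref{lower} give
\begin{equation}\label{U}
|U|\gtrsim1,\qquad\|\nabla U\|_{L^2}\lesssim1,\qquad\|\db_\nabla U\|_{L^2}^2\lesssim\delta,\qquad\|h+\mu\|_{L^2}\lesssim\epsilon .
\end{equation}

\fbox{\textit{Step 2.}} We estimate the area of a random zero set. Let $v=\sum_lt_lU_l$, where the $t_l$ are independent standard complex Gaussians. Since $U$ never vanishes, $T_v=\{v=0\}$ is almost surely a smooth oriented surface of degree $d$.

At a zero of $v$, write $\nabla v=\alpha_1+i\alpha_2$ in a unitary frame. Then
\[
\big(1-\omega(\vec T_v)\big)|\alpha_1\wedge\alpha_2|=|\alpha_1\wedge\alpha_2|-\ang{\alpha_1\wedge\alpha_2,\omega}\le|\db_\nabla v|^2 .
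\]
Conditioning a centered Gaussian vector on $v(x)=0$ does not increase variances. So the Kac--Rice formula \cite[Chapter 6]{AW} gives
\begin{equation}\label{kac}
\mathbb E\big[\M(T_v)-\pi d\big]\le\int_X\frac{\mathbb E\big[|\db_\nabla v|^2\,\big|\,v(x)=0\big]}{\pi|U|^2}\le\int_X\frac{|\db_\nabla U|^2}{\pi|U|^2}\lesssim\delta .
\end{equation}

\fbox{\textit{Step 3.}} We estimate the flat distance on the event $|t_0|\ge1$. Put $Y=\sum_{l\ge1}t_lU_l$ and $v'=v/t_0$, so that $|v'-u|\le|Y|$.

With $j_v=\ang{\nabla v,iv}/|v|^2$ we have $F+dj_v=2\pi T_v$, and hence $J-2\pi T_v=d(j-j_v)$. The function $\Xi=u\overline{v'}/|v'|$ takes values in the closed unit disc and satisfies
\[
j-j_v=\ang{d\Xi,i\Xi}-2hj_v,\qquad|d\Xi|+|j_v|\lesssim|\nabla u|+|\nabla v|/|v| .
\]
Let $\psi$ be a smooth function on $\C$ which equals $\arg$ on $\{|\cdot-1|\le1/2\}$. Where $|\Xi-1|\le1/2$ we have $\ang{d\Xi,i\Xi}-d(\psi\circ\Xi)=-2h\,d\arg\Xi$. Elsewhere we have $h+|Y|^2\gtrsim1$. Subtracting the exact form $d(\psi\circ\Xi)$ from $j-j_v$, we obtain
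\[
\Fl(J-2\pi T_v)\lesssim I:=\int_X\big(h+|Y|^2\big)\Big(|\nabla u|+\frac{|\nabla v|}{|v|}\Big).
\]
At each point $Y$ has variance $\mu$, and $\mathbb E|v|^{-3/2}\lesssim|U|^{-3/2}\lesssim1$. H\"older's inequality with exponents $6,6,3/2$ and \eqref{U} give
\[
\mathbb E[I]\lesssim\int_X(h+\mu)|\nabla U|\lesssim\epsilon .
\]
The event $|t_0|\ge1$ has probability $e^{-1}$. By Markov's inequality and \eqref{kac}, it contains an outcome for which $T_v$ satisfies both estimates.
\end{proof}

\subsection{Proof of stability for pairs}
\begin{proof}[Proof of Theorem \ref{main}]
If $\epsilon>\epsilon_0$ there is nothing to prove, as all masses are bounded. Otherwise Lemma \ref{flow}, Proposition \ref{random} and Theorem \ref{cycles} give a curve $D$ with $\Fl(J(u,\nabla)-2\pi D)\lesssim\sqrt\delta+\epsilon$. It remains to show that the minimizer with divisor $D$ satisfies $\Fl(J(u_0,\nabla_0)-2\pi D)\lesssim\epsilon$.

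This minimizer is regular, and $b=0$ in Lemma \ref{coulomb}. Thus $s=e^\varphi u_0$ is a holomorphic section of $\mathcal O(d)$ with divisor $D$. We have $J(u_0,\nabla_0)-2\pi D=-d(2hj/|u_0|^2)$, and holomorphicity gives
\[
|j|/|u_0|^2=\big|d\log|u_0|\big|\le\big|d\log|s|\big|+C/\epsilon .
\]
The set $E=\{|u_0|<1/2\}$ has volume at most $C\epsilon^2$. In affine coordinates, each logarithmic partial derivative of $s$ is a sum of at most $d$ simple poles along the corresponding coordinate line. By Fubini's theorem, $\int_E|d\log|s||\lesssim|E|^{1/2}$. Hence
\[
\Fl\big(J(u_0,\nabla_0)-2\pi D\big)\lesssim\int_{X\setminus E}h|\nabla_0u_0|+|E|^{1/2}+\frac{|E|}\epsilon\lesssim\epsilon .\qedhere
\]
\end{proof}

\subsection{The rates are optimal}\label{optimal}
Let $D$ be a smooth curve, given locally by $\{w=0\}$. Let $\alpha$ be the real part of a smooth $(2,0)$-form which equals $\bar z\,dz\wedge dw$ near the origin. Then there is a vector field $Y$ with $D(\iota_Yd\alpha)\ne0$. Let $T_t$ be the image of $D$ under the flow of $Y$.

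Since $D$ minimizes area, $\M(T_t)-\pi d=O(t^2)$. On the other hand, every curve $D'$ vanishes on $\alpha$. So $\Fl(T_t-D')\ge|T_t(\alpha)|/\|d\alpha\|_{L^\infty}$, which is of order $|t|$. Thus the power $1/2$ in Theorem \ref{cycles} is optimal.

By \cite[Theorem 1.2]{PPS} there are pairs with $J\rightharpoonup2\pi T_t$ and $E_\epsilon\to2\pi\M(T_t)$ as $\epsilon\to0$. So the power is also optimal in Theorem \ref{main}.

Finally, take $\delta=0$. Cauchy's estimate for $s$ on balls of radius $\epsilon$ and Lemma \ref{coulomb} give $|\nabla_0u_0|\lesssim1/\epsilon$. Hence $|J(u_0,\nabla_0)|\lesssim\epsilon^{-2}$. The $\rho$-neighborhood of any curve $D'$ of degree $d$ has volume at most $C\rho^2$. Test with $\omega$, cut off to this neighborhood, where $\rho=c\epsilon$ and $c$ is small. This gives $\Fl(J(u_0,\nabla_0)-2\pi D')\gtrsim\epsilon$ for every $D'$.

\appendix
\section{Perturbation of monic polynomials}\label{appendix}
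\begin{proof}[Proof of Lemma \ref{poly}]
Put $t_i=(f_i-f_i')/r$. Expanding the products, we have
\begin{equation}\label{expand}
P_{f'}-P_f=r\sum_{S\ne\emptyset}\Big(\prod_{i\in S}t_i\Big)v_S(f),\qquad v_S(f')=\sum_{S'\supset S}\Big(\prod_{i\in S'\setminus S}t_i\Big)v_{S'}(f).
\end{equation}
This proves (i).

For (ii), let $v=P_{f'}-P_f$ and $\rho=2\max(r,|v|_f)$. If $W$ is at distance at least $\rho$ from every $f_i$, then $|v_S(W)|\le|P_f(W)|/\rho$ for all $S$. Hence $|v(W)|\le|P_f(W)|/2$. By Rouch\'e's theorem, $P_f$ and $P_{f'}$ have equally many roots in each component of $\bigcup_iB_\rho(f_i)$. So $\G(f,f')\le2d\rho$.

For (iii), the polynomials $v_S$ are bounded, which gives the first inequality. For the second, use the Newton basis $1,\ W-f_1,\ (W-f_1)(W-f_2),\dots$ of $V$. Its elements are of the form $r^{1-|S|}v_S$, and the coordinates of $v$ in it are at most $C|v|$.

In (iv), the bound for the derivative in $\eta$ is immediate. For the derivative in $P$, normalize $|v|_P=r$ and let $t\in\C$ with $|t|\le1$. By (ii), the roots $f'$ of $P+tv$ can be ordered so that $|f_i'-f_i|\lesssim r$. In the second formula of \eqref{expand}, the term $S'=S$ has coefficient one. So for $|S|=j$,
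\[
|\eta(v_S(f'))-\eta(v_S(f))|\lesssim H_{j+1}\le H_j .
\]
It follows that $|\Pi_{j,k}(\eta,P+tv)-\Pi_{j,k}(\eta,P)|\lesssim H_j^{k-1}H_{j+1}$. This difference is holomorphic in $t$, and Cauchy's estimate at $t=0$ completes the proof.
\end{proof}

\end{document}
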